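\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate]{label={\rm(\roman*)},leftmargin=2em}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Pb}{\overline{\mathcal{P}}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\Lf}{\mathcal{L}^{\mathrm f}}
\newcommand{\Hf}{\mathcal{H}^{\mathrm f}}
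\newcommand{\LM}{\mathcal{L}^{\mathcal M}}
\newcommand{\HM}{\mathcal{H}^{\mathcal M}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\llp}{(\mkern-4mu(}
\newcommand{\rrp}{)\mkern-4mu)}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\I}{I}
\DeclareMathOperator{\cor}{Cor}
\newcommand{\corM}{\cor^{\mathcal M}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Arr}{Arr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\CoLie}{\operatorname{Lie}^c}

\title[Formal multiple polylogarithms in positive characteristic]{Formal multiple polylogarithms and mixed Tate motives in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
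We prove that the Hopf algebra of formal multiple polylogarithms of an algebraically closed field of positive characteristic is isomorphic to the Bloch--K\v r\'\i\v z motivic Hopf algebra. The same holds for every infinite field of positive characteristic whose algebraic closure satisfies Beilinson--Soul\'e vanishing. We deduce that, in positive characteristic, the conjectural description of algebraic $K$-theory by formal multiple polylogarithms is equivalent to the Beilinson--Soul\'e conjecture.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Formal multiple polylogarithms and Goncharov's program}
The multiple polylogarithm of weight $n_1+\dots+n_k$ is the analytic continuation of the series
\[
\Li_{n_1,\dots,n_k}(x_1,\dots,x_k)=\sum_{0<m_1<\dots<m_k}\frac{x_1^{m_1}\cdots x_k^{m_k}}{m_1^{n_1}\cdots m_k^{n_k}}\,.
\]
These functions are linked by many identities, the best known being Abel's five-term equation for $\Li_2$. According to Goncharov's program \cite{Gon95,Gon01}, such identities should describe the mixed Tate motives and the rational algebraic $K$-theory of any field.

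Charlton, Matveiakin, Radchenko and Rudenko \cite{CMRR} gave this prediction a precise form. To an infinite field $F$ they attach a Hopf algebra $\Hf(F)$ of \emph{formal multiple polylogarithms}. Its relations are obtained by specializing functional equations whose arguments are rational functions of one variable. For a number field $F$ they construct a \emph{motivic realization}
\begin{equation}\label{eq:realization}
r_{\mathcal M}\colon \Hf(F)\lra \HM(F)
\end{equation}
with values in the Hopf algebra of framed mixed Tate motives. They conjecture that it is an isomorphism, and expect the two sides to agree over every field for which the right-hand side exists. They also conjecture \cite[\S4.3]{CMRR} that for every infinite field
\begin{equation}\label{eq:K}
\gr^n_\gamma K_{2n-i}(F)_\Q\cong H^i(\Hf(F),\Q)_n\,,\qquad 1\le i\le n\,.
\end{equation}

We address these conjectures in positive characteristic, in all weights. For $\HM(F)$ we take the Hopf algebra of Bloch and K\v r\'\i\v z \cite{BK}, which is defined for every field. It is the Tannakian Hopf algebra of mixed Tate motives whenever $F$ satisfies \emph{Beilinson--Soul\'e vanishing}, that is, $H^i(F,\Q(m))=0$ for $i\le0$ and $m\ge1$; see \cite{Lev93,EL}.

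Our main result, Theorem~\ref{thm:main}, is that \emph{the realization \eqref{eq:realization} exists and is an isomorphism for every algebraically closed field of characteristic $p>0$}. No conjecture is assumed here. In particular, over such a field every relation between motivic multiple polylogarithms follows from rational functional equations. For an arbitrary infinite field $F$ of characteristic $p$ we factor the extension of scalars as
\[
\HM(F)\twoheadrightarrow\Hf(F)\lra\HM(\overline F)\,.
\]
If $\overline F$ satisfies Beilinson--Soul\'e vanishing, then the first map is an isomorphism and \eqref{eq:K} holds for all $n$ and $i$ (Theorem~\ref{thm:K}). For \eqref{eq:K} the vanishing cannot be avoided: \emph{functorial isomorphisms \eqref{eq:K} exist for all infinite fields of characteristic $p$ if and only if the Beilinson--Soul\'e conjecture holds in characteristic $p$} (Corollary~\ref{cor:equiv}). We do not prove the conjectures in characteristic zero; see Remark~\ref{rem:zero}.

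The closest earlier work is by Kupers, Rudenko and Sierra. In \cite{KRS1} they extract from the $E_\infty$-homology of general linear groups a Lie coalgebra that maps onto the formal one. In \cite{KRS2} they identify it with the motivic Lie coalgebra for number fields, using the theorem of Borel and Yang; thus \eqref{eq:realization} is an isomorphism in that case. They have comparable results in transcendence degree one over a finite field. For general fields, versions of \eqref{eq:K} are known for $i=n$, for $n=2$ \cite{Sus90}, for $i=n-1$ \cite{Bol}, and, up to decomposable classes, for $n=3$ \cite{KRS1}. Kimura \cite{Kim} studies the realization of classical polylogarithms in the Bloch--K\v r\'\i\v z coalgebra under a vanishing hypothesis. Like \cite{KRS1,KRS2}, we use the rank filtration of $K$-theory and the vanishing theorem of Galatius, Kupers and Randal-Williams \cite{GKRW}. We need no computation of the homology of $\GL_n(F)$, and so no bound on the transcendence degree.

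\subsection{Outline of the paper}
We work with the Lie coalgebras of indecomposables $\Lf$ and $\LM$. In \S\ref{sec:cor} we define $\LM$ for smooth schemes and construct motivic correlators in it.

The next two sections prepare for the main argument. In \S\ref{sec:cofree} we use the Frobenius map to show that the correlators of a semi-local ring span a cofree Lie coalgebra modulo logarithms. In \S\ref{sec:K} we show that, modulo logarithms, $K$-theory contributes only correlators to the minimal model of the motivic cochains. Together these statements imply that the minimal model of a semi-local ring has no generators in degrees above one, and that correlators span the generators in degree one.

In \S\ref{sec:real} we apply this to the semi-local simplices over $F$ and determine the relations. Given a motivic relation, we join it to its Frobenius twist by a path of correlators. This path is a loop in $\LM$, and we fill it with correlators in two variables. Subtracting the boundary of the filling turns the path into a functional equation, from which the given relation follows.

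\section{Motivic correlators in positive characteristic}\label{sec:cor}

From now on all fields have characteristic $p>0$, and $k_0=\F_p(\theta)$ is a rational function field. By a \emph{scheme} we mean a connected localization of a smooth affine scheme over a field. It is a cofiltered limit of smooth affine $\F_p$-schemes, and the functors that we use turn such limits into colimits. Coefficients are rational. Tensor products, colimits and quotients of complexes, algebras and spectra are derived.

\subsection{Formal correlators}
We recall the definitions of \cite[\S2]{CMRR}. The space $\A_n(F)$ is spanned by elements $\llp x_0,\dots,x_n\rrp$ with $x_i\in F$. They are invariant under cyclic shifts and translations, and under scaling if $n\ge2$. In addition,
\[
\llp0,\dots,0\rrp=\llp1,0,\dots,0\rrp=0\,,\qquad \llp0,x\rrp+\llp0,y\rrp=\llp0,xy\rrp\quad(x,y\ne0)\,.
\]
Thus $\A_1(F)=F^\times_\Q$. With indices modulo $n+1$, the cobracket is
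\begin{equation}\label{eq:cobracket}
\delta\llp x_0,\dots,x_n\rrp=\sum_{j=0}^n\sum_{i=1}^{n-1}\llp x_j,\dots,x_{j+i}\rrp\wedge\llp x_j,x_{j+i+1},\dots,x_{j+n}\rrp\,.
\end{equation}
Given a discrete valuation with uniformizer $\pi$, one translates a nonconstant tuple and scales it by a power of $\pi$ until its reduction is defined and nonconstant. Taking this reduction gives a morphism of Lie coalgebras $\Sp$.

The quotient $\Lf(F)=\A(F)/\R(F)$ is defined inductively. One has $\R_1(F)=0$, and for $n\ge2$ the space $\R_n(F)$ is spanned by $\Sp_{t\to1}Z-\Sp_{t\to0}Z$, where $Z\in\A_n(F(t))$ and $\delta Z$ vanishes in $\bigwedge^2\Lf(F(t))$. The class of $\llp x_0,\dots,x_n\rrp$ is the correlator $\cor(x_0,\dots,x_n)$. By \cite[\S2.4]{CMRR},
\begin{equation}\label{eq:frob}
\cor(x_0^p,\dots,x_n^p)=p^n\cor(x_0,\dots,x_n)\,.
\end{equation}
Finally, $\Hf(F)$ is the universal coenveloping coalgebra $U^c(\Lf(F))$.

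\subsection{The motivic Lie coalgebra}
An \emph{algebra} is a commutative differential graded algebra $N=\bigoplus_{n\ge0}N(n)$ with an additional grading by weight, such that $N(0)=\Q$. It has a minimal model $\Sym(V)$ with $dV_n\subseteq\Sym^{\ge2}(V_{<n})$. Let $Q=\bigoplus Q_n$ be the functor of derived indecomposables. It preserves colimits, and $H^iQ_n(N)=V^i_n$. The component $V^1\to\bigwedge^2V^1$ of the differential makes $H^1Q(N)$ a Lie coalgebra.

We will use the following observation, which is proved by induction on the weight.

\begin{remark}\label{rem:BS}
Suppose that $H^i(N(m))=0$ for $i\le0$ and $1\le m<n$. Then $V_m^{\le0}=0$ for $m<n$, so decomposable elements of weight at most $n$ have degree at least $2$. In particular, $H^1(N(m))$ is the kernel of the cobracket on $V^1_m$ for $m\le n$.
\end{remark}

For a scheme $X$, consider the algebra of motivic cochains $\N(X)=\bigoplus_nR\Gamma(X,\Q(n))$ \cite{CD}. For a model by algebraic cycles and the comparison with \cite{BK}, see \cite{EL}. We put
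\[
Q(X)=Q(\N(X))\,,\qquad\LM(X)=H^1Q(X)\,,\qquad\HM(X)=U^c(\LM(X))\,.
\]
Then $\LM_1(X)=\cO(X)^\times_\Q$. We will see in Proposition~\ref{prop:span} that $H^iQ(F)=0$ for $i\ge2$; for $F$ algebraic over $\F_p$ one simply has $\N(F)\simeq\Q$ by \cite{Qui}. Hence $\HM(F)$ is the zeroth cohomology of the bar construction of $\N(F)$, which is the Bloch--K\v r\'\i\v z Hopf algebra.

\subsection{Symbols and correlators}
For a positively graded Lie coalgebra $\cL$, the \emph{symbol} $\cS\colon\cL_n\to\cL_1^{\otimes n}$ is obtained by iterating the components $\cL_m\to\cL_{m-1}\otimes\cL_1$ of $\delta$. If $\delta$ is injective in all weights $\ge2$, then $\cS$ is injective. This is dual to the fact that a Lie algebra generated in weight one is spanned by left-normed brackets.

Call a scheme $Y$ \emph{diagonal} if $H^i(Y,\Q(n))=0$ for $i\ne n$. By Remark~\ref{rem:BS}, the symbol is then injective on $\LM(Y)$.

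\begin{lemma}\label{lem:diagonal}
The following schemes are diagonal:
\begin{enumerate}
\item the complement of finitely many hyperplanes in an affine space over $\F_p$ or $k_0$;
\item the open subset of $\mathbb G_{m,\F_p}^d$ on which $\prod_{i\in J}x_i\ne1$ for all nonempty $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Finite fields are diagonal \cite{Qui}. For a smooth divisor $D\subset Y$ there is a Gysin sequence
\[
H^i(Y,\Q(n))\lra H^i(Y\setminus D,\Q(n))\lra H^{i-1}(D,\Q(n-1))\,.
\]
So $Y\setminus D$ is diagonal if $Y$ and the components of $D$ are. With homotopy invariance this shows that $k_0$ is diagonal, and gives (i) by induction on the dimension and the number of hyperplanes. The same induction applies to complements of translated subtori of codimension one in a torus over $\overline\F_p$. A transfer argument then gives (ii).
\end{proof}

A tuple of functions on $X$ is \emph{admissible} if each difference of its entries is zero or invertible. Let $\A(X)$ be the span of the admissible tuples in $\A$ of the function field. It is a Lie subcoalgebra, and $\A_1(X)=\LM_1(X)$.

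\begin{lemma}\label{lem:mu}
If $Y$ is diagonal, the identity in weight one extends uniquely to a morphism of Lie coalgebras $\mu\colon\A(Y)\to\LM(Y)$.
\end{lemma}

\begin{proof}
Suppose that $\mu$ is defined in weights $<n$, and let $a\in\A_n(Y)$. Then $\mu(\delta a)$ is a cocycle of degree $2$ in the minimal model. Its class in $H^2(Y,\Q(n))$ vanishes, by diagonality if $n\ge3$ and by the Steinberg relation if $n=2$. The degree one part of the model is $V^1$, and $d$ is injective on $V^1_n$. So $\mu(\delta a)=d\mu(a)$ for a unique $\mu(a)\in V^1_n$.
\end{proof}

\begin{definition}
An admissible tuple $x$ on $X$ with $m$ distinct entries is the pullback of a tuple $\tilde x$ of coordinates on the configuration space $\Conf_m(\mathbb A^1_{\F_p})$, which is diagonal. The \emph{motivic correlator} $\corM(x)\in\LM(X)$ is the pullback of $\mu\llp\tilde x\rrp$. We write $\cP(X)\subseteq\LM(X)$ for the span of the motivic correlators.
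\end{definition}

The symbols of $\corM(x)$ and $\llp x\rrp$ agree. Hence $\corM=\mu$ on every diagonal scheme. It follows that motivic correlators are well defined, commute with pullbacks, and have the cobracket \eqref{eq:cobracket}. We also get a way to prove identities between them.

\begin{corollary}\label{cor:transfer}
Let $Z$ be a combination of admissible tuples on a diagonal scheme $Y$. Suppose that $Z$ has zero symbol, as it does if it vanishes in $\Lf$ or in $\LM$ of the function field of $Y$. Then $\corM(f^*Z)=0$ for every $f\colon X\to Y$.
\end{corollary}

In particular, motivic correlators satisfy \eqref{eq:frob} and the defining relations of $\A$. So for every field we have a morphism of Lie coalgebras $\corM\colon\A(F)\to\LM(F)$.

\subsection{Punctured lines and specialization}
A \emph{punctured line} over $X$ is a scheme $U=\mathbb A^1_X\setminus\{a_1,\dots,a_m\}$, where $m\ge0$ and $a_i-a_j$ is invertible for $i\ne j$. Let $t$ be its coordinate. We view the cofree Lie coalgebra $\CoLie(\Q^m)$ as the space of words in $1,\dots,m$ modulo shuffle products.

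\begin{lemma}\label{lem:line}
For $i\ge2$ the map $H^iQ(X)\to H^iQ(U)$ is surjective. There is an exact sequence of Lie coalgebras
\[
\LM(X)\lra\LM(U)\overset{g}\lra\CoLie(\Q^m)\lra0\,,
\]
in which $g$ sends $\corM(t,a_{i_1},\dots,a_{i_n})$ to the word $i_1\cdots i_n$.
\end{lemma}

\begin{proof}
By the Gysin sequence, $\N(U)$ is free over $\N(X)$ on $1$ and the classes of $t-a_i$. Therefore $\N(U)\otimes_{\N(X)}\Q$ is the square-zero algebra $\Q\oplus\Q^m[-1]$. Its minimal model is the Chevalley--Eilenberg complex of $\CoLie(\Q^m)$. Applying $Q$ gives a cofiber sequence $Q(X)\to Q(U)\to\CoLie(\Q^m)[-1]$, and it remains to compute $g$.

Put $x_0=t$ in \eqref{eq:cobracket}. Each term with $j\ne0$ has a factor from $\LM(X)$, which $g$ kills. The terms with $j=0$ give deconcatenation. The formula for $g$ follows by induction on $n$.
\end{proof}

\begin{lemma}\label{lem:sp}
For $a\in F\cup\{\infty\}$ there is a retraction $\Sp^{\mathcal M}_{t\to a}\colon\LM(F(t))\to\LM(F)$ such that $\Sp^{\mathcal M}_{t\to a}\circ\corM=\corM\circ\Sp_{t\to a}$.
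\end{lemma}

\begin{proof}
Let $\pi$ be a function on a scheme $X$ whose zero locus is a smooth connected divisor $i\colon D\to X$, and let $j$ be the inclusion of the complement. By purity \cite{CD}, the algebra $\bigoplus_nR\Gamma(D,i^*j_*\Q(n))$ is the tensor product of $\N(D)$ with the exterior algebra on the class of $\pi$. Its Lie coalgebra is therefore $\LM(D)\oplus\Q\cdot\pi$. Projection to the first summand gives a morphism of Lie coalgebras
\[
\Sp^{\mathcal M}\colon\LM(X\setminus D)\lra\LM(D)\,.
\]
It is natural in the pair $(X,\pi)$, agrees with restriction on classes from $X$, and kills $\pi$. We apply this to the local ring $\cO$ of $a$, with $\pi=t-a$ or $\pi=1/t$.

Let $x$ be a nonconstant tuple in $F(t)$. After a translation its distinct entries are $z_1=0,z_2,\dots,z_m$. Let $\nu_{ij}$ be the valuation of $z_i-z_j$. Choose a spanning tree on $\{1,\dots,m\}$ that maximizes the sum of $\nu_e$ over its edges $e$. Then $\nu_e\ge\nu_{ij}$ for every edge $e$ on the path from $i$ to $j$.

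Regard $\pi$ as a variable and introduce a variable $u_e$ for each edge. Define $\tilde z_i\in\F_p[\pi^{\pm1},u_e]$ by requiring that $\tilde z_1=0$ and that the difference along $e$ be $\pi^{\nu_e}u_e$. The functions $\pi^{-\nu_{ij}}(\tilde z_i-\tilde z_j)$ are polynomials, and become linear forms at $\pi=0$. Let $X$ be the open subset of $\Spec\F_p[\pi,u_e]$ on which they are all invertible.

The tuple $x$ is the pullback of a tuple $\tilde x$ of the $\tilde z_i$ under a map $\Spec\cO\to X$ that preserves $\pi$. The divisor $D=\{\pi=0\}$ is diagonal, and $\Sp(\tilde x)$ is an admissible tuple on $D$ that pulls back to $\Sp(x)$. Both specializations commute with $\delta$, and they agree in weight one. So $\Sp^{\mathcal M}\corM(\tilde x)$ and $\corM\Sp(\tilde x)$ have the same symbol. They are therefore equal in $\LM(D)$, and we pull this equality back to $F$.
\end{proof}

\section{Correlators modulo logarithms}\label{sec:cofree}

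In this section we show that $\Pb=\cP/\cP_1$ is cofree, first for fields and then for semi-local rings.

A positively graded Lie coalgebra $\cL$ is cofree if and only if $H^2(\cL)=0$. In that case $H^i(\cL,M)=0$ for $i\ge2$ and every graded comodule $M$. We also need the fact that \emph{a graded quotient of a cofree Lie coalgebra is cofree}. For finitely many cogenerators this is dual to the Shirshov--Witt theorem on subalgebras of free Lie algebras \cite{Reu}. The general case follows because $H^2$ commutes with filtered unions.

\subsection{Fields}
The next proof combines Rudenko's description of the cobracket by words \cite{Rud} with a Vandermonde argument. The latter is modelled on \cite{CGRR}, with the Frobenius map in place of the distribution relations.

\begin{proposition}\label{prop:field}
For every field $F$ the Lie coalgebra $\Pb(F)$ is cofree.
\end{proposition}

\begin{proof}
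Put $\I(x_0;x_1,\dots,x_n;x_{n+1})=\corM(x_1,\dots,x_{n+1})-\corM(x_0,\dots,x_n)$, and $\I(x_0;x_1)=0$. The formula of \cite[\S3.1]{CMRR},
\begin{equation}\label{eq:deltaI}
\delta\I(x_0;\dots;x_{n+1})=\sum_{i<j}\I(x_0;x_1,\dots,x_i,x_j,\dots,x_n;x_{n+1})\wedge\I(x_i;x_{i+1},\dots,x_{j-1};x_j)\,,
\end{equation}
holds here too, because it can be checked on symbols over a configuration space.

Consider words $z=[n_1,x_1|\cdots|n_k,x_k]$ with $k\ge1$, $n_i\ge1$ and $x_i\in F^\times$. The \emph{degree} of $z$ is $d=\sum n_i$. Write
\[
(b_0,\dots,b_d)=(1,\{0\}^{n_1-1},x_1,\{0\}^{n_2-1},x_1x_2,\dots,\{0\}^{n_k-1},x_1\cdots x_k)\,.
\]
For $n\ge d$ put
\[
L_n(z)=(-1)^k\I(0;\{0\}^{n-d},b_0,\dots,b_{d-1};b_d)\in\Pb_n(F)\,,
\]
and for $n<d$ put $L_n(z)=0$. This is the multiple polylogarithm $\Li_{n-d;n_1,\dots,n_k}(x_1,\dots,x_k)$. Let $\cE_d\subseteq\Pb(F)$ be the span of all $L_n(z)$ with $\deg z\le d$. We need three properties.

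\smallskip
\emph{(a) We have $\Pb_n(F)\subseteq\cE_{n-1}$.} After a translation, every correlator is a telescoping sum
\[
\corM(0,x_1,\dots,x_n)=\sum_{i=1}^{n}\I(0;\{0\}^i,x_1,\dots,x_{n-i};x_{n-i+1})\,.
\]
For $n\ge2$, a summand vanishes if its endpoint is zero or if all its middle entries are zero. Otherwise, after scaling, it is $\pm L_n(z)$ with $\deg z<n$.

\smallskip
\emph{(b) If $\deg z=d$, then}
\begin{equation}\label{eq:deconcat}
\delta L_n(z)\equiv\sum_{z=z'z''}\ \sum_{a+b=n}L_b(z'')\wedge L_a(z')\quad\text{modulo}\quad\sum_{i+j<d}\cE_i\wedge\cE_j\,.
\end{equation}
Apply \eqref{eq:deltaI}. Suppose first that the second factor starts at a zero to the left of $b_0$. It vanishes if it ends at a zero or at $b_0$. If it ends at $b_d$, the first factor vanishes in $\Pb(F)$. The other endpoints give the right-hand side of \eqref{eq:deconcat}. Suppose now that the second factor starts at some $b_l$ and has weight $e\ge2$. Then the first factor lies in $\cE_{d-e}$, and the second lies in $\cE_{e-1}$ by (a).

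\smallskip
\emph{(c) The maps $L_n$ kill quasi-shuffle products of words.} Here the product of two letters is $[n+n',xx']$. When the $x_i$ are independent variables, the relation holds in $\Lf$; see \cite[\S4.2]{CMRR} and \cite[Proposition~3.10]{Rud}. By Lemma~\ref{lem:diagonal}(ii) and Corollary~\ref{cor:transfer}, it holds for the arguments $x_it\in F(t)$, for any $x_i\in F^\times$. Now apply $\Sp^{\mathcal M}_{t\to1}$. Each tuple involved has the entry $b_0=1$, and its specialization is its value at $t=1$ unless all entries become $1$. That can happen only if all $x_i=1$. In this last case every term of the relation is defined over $\F_p$, and so is zero.

\smallskip
By (b), the associated graded $G=\bigoplus G_{d,n}$ of the filtration $\cE$ is a Lie coalgebra, graded by degree $d\ge1$ and by weight $n$. Fix $w$. The subspace $\bigoplus_{n>dw}G_{d,n}$ is a coideal; let $G'$ be the quotient.

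Let $\mathcal W$ be the space of words modulo quasi-shuffle products. It is the Lie coalgebra of indecomposables of the quasi-shuffle Hopf algebra. That Hopf algebra is a tensor coalgebra, so $H^2(\mathcal W)=0$. By (b) and (c), the maps
\[
L=\sum_{n\le dw}L_n\colon\mathcal W_d\lra\bigoplus_{n\le dw}G_{d,n}
\]
form, up to an overall sign, a morphism of Lie coalgebras $\mathcal W\to G'$ graded by degree.

Let $\phi$ raise every $x_i$ in a word to the $p$-th power. By \eqref{eq:frob} we have $L(\phi^jz)=\sum_np^{jn}L_n(z)$ for all $j\ge0$. The Vandermonde determinant shows that the image of $L$ contains each $L_n(z)$. So $L$ is surjective, and $G'$ is cofree.

Since $G$ and $G'$ agree in weights $\le w$, we get $H^2(G)_w=0$. The filtration $\cE$ is finite in each weight, so $H^2(\Pb(F))_w=0$.
\end{proof}

\subsection{Semi-local rings}
\emph{Until the end of \S\ref{sec:K}, let $\cO$ be a semi-local ring that contains $k_0$ and whose spectrum is a scheme in our sense.} Its \emph{test fields} are its field of fractions and the residue fields of its maximal ideals. A vector with entries in $k_0$ is \emph{generic} if it avoids a given hypersurface over each test field. Such vectors exist because $k_0$ is infinite.

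The proof above does not apply to $\cO$, since concatenation of words does not preserve admissibility. We get around this by moving correlators into general position. The following identity is a form of the decomposition relation of \cite{KRS1}.

\begin{lemma}\label{lem:decomp}
Let $n\ge2$. There are rational numbers $c_\iota$, indexed by the sequences $\iota=(e_1,\dots,e_n)$ of edges that form a tree on $\{0,\dots,n\}$, with the following property. Let $x$ be a nonconstant admissible tuple over $\cO$, let $y\in k_0^{n+1}$ be generic, and put $\lambda_{ij}=(x_i-x_j)/(y_i-y_j)$. Then
\begin{equation}\label{eq:decomp}
\corM(x)=\corM(y)+\sum_\iota c_\iota\corM(0,\lambda_{e_1},\dots,\lambda_{e_n})\,,
\end{equation}
and all the tuples in this formula are admissible.
\end{lemma}

\begin{proof}
Each step in the computation of the symbol deletes one entry and records its difference with a remaining entry. So, with $x_{ij}=x_i-x_j$, a tuple with distinct entries has symbol $\sum_\iota s_\iota\,x_{e_1}\otimes\dots\otimes x_{e_n}$ for universal integers $s_\iota$ indexed by trees. Put $c_\iota=s_\iota/n$.

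Suppose first that we are over a field, and that the $y_i$ are distinct. On the line punctured at the points $\lambda_{ij}$, consider
\[
Z=\corM(x_0-ty_0,\dots,x_n-ty_n)-\sum_\iota c_\iota\corM(t,\lambda_{e_1},\dots,\lambda_{e_n})\,.
\]
By the Dynkin--Specht--Wever theorem \cite{Reu}, the symbol on $\CoLie_n$ followed by the projection back to $\CoLie_n$ is multiplication by $n$. Hence $g(Z)=0$, and $Z$ is constant by Lemma~\ref{lem:line}. Comparing its specializations at $0$ and $\infty$ gives \eqref{eq:decomp}.

In general, consider the affine space over $k_0$ of tuples that satisfy the same equalities between entries as $x$. Let $Y$ be the complement of the zeros of those linear forms $\lambda_e$ and $\lambda_e-\lambda_{e'}$ that are not identically zero. The identity holds over the function field of $Y$, and $x\in Y(\cO)$ for generic $y$. Now apply Corollary~\ref{cor:transfer}.
\end{proof}

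\begin{lemma}\label{lem:moving}
Let $C\subseteq\Pb(\cO)$ be a finite-dimensional subspace. There are variables $X=(X_1,\dots,X_r)$ and finitely many tuples $T_\alpha(X)$ of variables and zeros with the following property. For each nonzero $f\in\F_p[X]$ there is $\xi\in\cO^r$ such that $f(\xi)$ is invertible, the tuples $T_\alpha(\xi)$ are admissible, and $C$ lies in the span of the $\corM(T_\alpha(\xi))$.
\end{lemma}

\begin{proof}
Choose finitely many correlators whose span contains $C$, and apply \eqref{eq:decomp} to each. Collect all the auxiliary parameters in one vector $y$. Let $\tau_1(y),\dots,\tau_s(y)$ be the tuples on the right-hand sides, and let $\xi_\alpha(y)$ be the list of the entries of $\tau_\alpha(y)$ that are not identically zero. We obtain $T_\alpha$ by replacing each of these entries with a new variable.

Over a test field $\kappa$, the entries of each list $\xi_\alpha$ are algebraically independent functions of $y$. Indeed, the differences $y_i-y_j$ along the edges of a tree are linearly independent. For a power $q$ of $p$, the same holds for the list $\xi_\alpha^{(q)}$ obtained by raising the coefficients of $\xi_\alpha$ to the $q$-th power. So for independent copies $y^{[1]},\dots,y^{[s]}$ of $y$, the rational function
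\[
f\bigl(\xi_1^{(q)}(y^{[1]}),\ \xi_2^{(q^2)}(y^{[2]}),\ \dots,\ \xi_s^{(q^s)}(y^{[s]})\bigr)
\]
is nonzero over $\kappa$. The degrees of its numerator and denominator are bounded independently of $q$.

Take $q$ larger than this bound. Then the substitution $y^{[\alpha]}_i=y_i^{q^\alpha}$ is injective on the monomials that occur. Hence $f(\xi(y))\ne0$ in $\kappa(y)$, where
\[
\xi(y)=\bigl(\xi_1(y)^q,\ \xi_2(y)^{q^2},\ \dots,\ \xi_s(y)^{q^s}\bigr)\,.
\]
For generic $y$ the element $f(\xi(y))$ is thus invertible. By \eqref{eq:frob}, $\corM(T_\alpha(\xi(y)))$ is a nonzero multiple of $\corM(\tau_\alpha(y))$.
\end{proof}

\begin{proposition}\label{prop:cofree}
The Lie coalgebra $\Pb(\cO)$ is cofree.
\end{proposition}

\begin{proof}
Let $\omega$ be a $2$-cocycle of weight $w$. It lies in $\bigwedge^2C$ for a finite-dimensional graded subspace $C$ of weights $<w$. Take tuples $T_\alpha$ of weights $<w$ as in Lemma~\ref{lem:moving}. By Proposition~\ref{prop:field}, the elements $\corM(T_\alpha)\in\Pb(\F_p(X))$ lie in a cofree subcoalgebra $\cL$ with finitely many cogenerators.

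The subcoalgebra $\cL_{\le w}$ is finite-dimensional. So its inclusion lifts, for some $f$, to a morphism of Lie coalgebras $\cL_{\le w}\to\Pb(\F_p[X,f^{-1}])$ that preserves the elements $\corM(T_\alpha)$. Evaluation at the point $\xi$ of Lemma~\ref{lem:moving} gives a morphism $\cL_{\le w}\to\Pb(\cO)$ whose image contains $C$.

The kernel $J$ of this morphism is a coideal of $\cL$, and its image is $(\cL/J)_{\le w}$. Since $\cL/J$ is cofree, $\omega$ is a coboundary.
\end{proof}

\section{Correlators and algebraic \texorpdfstring{$K$}{K}-theory}\label{sec:K}

Fix $w\ge2$. For a scheme $X$, let $\Xi_w(X)$ be the cofiber of $\cP_w(X)[-1]\to\tau^{\ge1}Q_w(X)$. Thus
\[
H^1\Xi_w=\LM_w/\cP_w\,,\qquad H^i\Xi_w=H^iQ_w\quad(i\ge2)\,.
\]
Our goal in this section is to prove that $\Xi_w(\cO)=0$.

\subsection{Characteristic classes}\label{sec:classes}
For an algebra $N$, let $N^\sharp$ be the algebra $\bigoplus_nN(n)[2n]$, and let $\widehat N=\prod_nN(n)[2n]$. Suppose that $N^\sharp$ is connective, as it is for $N=\N(X)$. We then model it by a graded simplicial commutative $\Q$-algebra. Let $P_r(N)$ be the simplicial set of polynomials
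\[
u^r+c_1u^{r-1}+\dots+c_r\,,\qquad c_i\in N^\sharp\text{ of weight }i\,.
\]
Multiplication makes $P(N)=\coprod_rP_r(N)$ a graded commutative monoid. The additive group $P_1(N)$ acts on it by the substitutions $u\mapsto u+x$. Newton's formulas define a morphism of monoids
\[
\ch\colon P(N)\lra(\widehat N,+)\,,\qquad\prod(u+y_i)\longmapsto\sum e^{y_i}\,.
\]
It is equivariant if $x\in P_1(N)$ acts on $\widehat N$ by multiplication by $e^x$. All of this is natural in $N$.

For a scheme $X=\Spec S$, consider the graded $E_\infty$-monoid $\B(X)=\coprod_rB\!\GL_r(S)$. The group $B\!\GL_1(S)$ acts on it by tensor product. We also consider the algebras
\[
R(X)=\Q[\B(X)]\,,\qquad R^{\mathrm{Th}}(X)=\bigoplus_r\bigl(\Q[S^r]/\Q[\text{unimodular vectors}]\bigr)_{h\!\GL_r(S)}\,,
\]
in which the weight is $r$ and the product is given by direct sum. The zero vector defines a morphism $R\to R^{\mathrm{Th}}$. We use two natural transformations:
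\begin{enumerate}
\item the Chern polynomial $c\colon\B\to P(\N)$, a morphism of graded $E_\infty$-monoids that is equivariant for $c_1\colon B\!\GL_1\to P_1(\N)$;
\item the Thom class $R^{\mathrm{Th}}\to\N^\sharp$, a morphism of algebras. Its restriction to $R$ is the Euler class $e\colon R\to\N^\sharp$, which is given by the constant term of $c$.
\end{enumerate}

Up to homotopy, these are standard properties of Chern and Thom classes. The higher coherences exist and are unique for the following reason. Let $Z$ be a product of simplicial schemes $B\!\GL_r$ over $\F_p$, or the Thom space of the tautological bundle on such a product. By the projective bundle theorem and \cite{Qui}, we have $H^i(Z,\Q(n))=0$ for $i\ne2n$. So all the relevant mapping spaces of presheaves on smooth affine $\F_p$-schemes are discrete.

\subsection{The rank filtration}
Put $E_r=Q_r(R(\cO))$, and let $K$ be the rationalized group completion of $\B(\cO)$, regarded as a connective spectrum. We use two known results.
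\begin{enumerate}
\item[(K1)] For a connected semi-local ring with infinite residue fields, $\pi_jE_r=0$ for $j<2r-2$ \cite[Theorem~A]{GKRW}.
\item[(K2)] The Chern character $K_j(\cO)_\Q\to\bigoplus_nH^{2n-j}(\cO,\Q(n))$ is an isomorphism \cite{Lev98,Rio}. The summands with $n>j$ vanish because $\cO$ is semi-local \cite{Sou}.
\end{enumerate}

Let $N=\Sym(V)$ be the minimal model of $\N(\cO)$. Put
\[
\Lambda=\Sym(V_1)=\textstyle\bigwedge^\bullet\cO^\times_\Q\,,\qquad\overline N=N\otimes_\Lambda\Q=\Sym(V_{\ge2})\,.
\]

\begin{proposition}\label{prop:rank}
For $i\ge1$, the image of $H^i(\overline N(w))\to H^iQ_w(\cO)$ is contained in the image of the map $Q_w(e)\colon\pi_{2w-i}E_w\to H^iQ_w(\cO)$.
\end{proposition}

\begin{proof}
Write $\B=\B(\cO)$ and $G=B\cO^\times$. By (K2) and induction on $n$, both $N(n)[2n]$ and $V_n[2n]$ are $n$-connective. In particular $\widehat N\simeq N^\sharp$. The morphism $\ch\circ c$ induces a $G$-equivariant map $K\to N^\sharp$, which is an equivalence by (K2).

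Since $P_1(\Lambda)=P_1(N)$, the group $G$ acts on $N^\sharp$ through a ring map $\Q[G]\to\Lambda^\sharp$. This map is an equivalence: both homotopy rings are exterior algebras on $\pi_1=\cO^\times_\Q$, and the map is an isomorphism on $\pi_1$. Therefore
\begin{equation}\label{eq:orbits}
K_{hG}\simeq N^\sharp\otimes_{\Lambda^\sharp}\Q=\overline N{}^\sharp\,.
\end{equation}

Next we recall the rank filtration of Rognes \cite{Rog}, in the form used in \cite{GKRW,KRS1}. Let $\B^{[r]}\to\B$ be the graded $E_\infty$-monoid freely generated by the truncation of $\B$ to ranks $\le r$, with its partial multiplication. This construction is functorial, so $G$ acts on it. Let $K^{[r]}$ be its rationalized group completion; then $K=\colim K^{[r]}$. The monoid $\B^{[r]}$ is obtained from $\B^{[r-1]}$ by freely attaching the cells of the pair $(\B_r,\B_r^{[r-1]})$. So $K^{[r]}/K^{[r-1]}$ and $E_r$ are both the complex of relative chains of this pair.

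Let $T=\Q\oplus V_w$ be the square-zero quotient of $N$. The group $G$ acts trivially on $P(T)$, because $P_1(T)$ is a point. Consider the $G$-invariant morphism of monoids
\[
\gamma\colon\B\overset{c}\lra P(N)\lra P(T)\overset{\ch_w}\lra V_w[2w]\,.
\]
By naturality, the map $K_{hG}\to V_w[2w]$ induced by $\gamma$ corresponds under \eqref{eq:orbits} to the projection onto the indecomposables of weight $w$.

The space $P_r(T)$ is a point for $r<w$, so the space of graded morphisms $\B^{[w-1]}\to P(T)$ is contractible. Hence $\gamma$ is equivariantly trivial on $\B^{[w-1]}$, and the projection factors as
\[
\overline N{}^\sharp\simeq K_{hG}\lra(K/K^{[w-1]})_{hG}\lra V_w[2w]\,.
\]
By (K1), the spectrum $K/K^{[w]}$ is $2w$-connective and $K/K^{[w-1]}$ is $(2w-2)$-connective. Moreover, $BG$ is simply connected. It follows that for $j<2w$ both maps
\[
\pi_jE_w\lra\pi_j(K/K^{[w-1]})\lra\pi_j(K/K^{[w-1]})_{hG}
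\]
are surjective.

It remains to identify the resulting map $E_w\to V_w[2w]$. It comes from the map of pairs $(\B_w,\B_w^{[w-1]})\to(P_w(T),*)$ followed by $\ch_w$. The map $Q_w(e)$ comes from the same map of pairs followed by the constant term $c_w$. On $P_w(T)$ we have $\ch_w=(-1)^{w-1}c_w/(w-1)!$, so the two maps have the same image.
\end{proof}

\subsection{Arrangements and the Euler class}
Let $\cC$ be the category of $\cO$-schemes obtained from $\Spec\cO$ by passing to a punctured line finitely many times, with all $\cO$-morphisms. It has finite products, so $\cC^{\mathrm{op}}$ is sifted. Every $U\in\cC$ has an $\cO$-point. By Lemma~\ref{lem:line}, the map $\Xi_w(\cO)\to\Xi_w(U)$ is surjective on cohomology, and an $\cO$-point gives a left inverse. So this map is an equivalence, and
\begin{equation}\label{eq:constant}
\Xi_w(\cO)\simeq\colim_{U\in\cC^{\mathrm{op}}}\Xi_w(U)\,.
\end{equation}

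We will trivialize the Euler class in this colimit. For this we need the following theorem of Lov\'asz and Mason on Dilworth truncations \cite{Lov,Mas}. We include a proof to make clear that the characteristic plays no role.

\begin{lemma}\label{lem:dilworth}
Let $W$ be a finite-dimensional vector space over an infinite field, and let $A_1,\dots,A_m$ be two-dimensional subspaces of $W^*$. For $v$ in a dense open subset of $W$, the lines $A_i\cap v^\perp$ are linearly independent if and only if $\dim\sum_{i\in J}A_i>|J|$ for every nonempty $J$.
\end{lemma}

\begin{proof}
The condition is clearly necessary. Conversely, let $v$ be the generic point of $W$. Choose generators $\omega_i$ of $\bigwedge^2A_i$, so that $a_i=\omega_i(v,-)$ spans $A_i\cap v^\perp$. Suppose that $\sum_{i\in J}c_ia_i=0$ is a nontrivial relation with minimal support.

Let $z$ be a vector killed by all $a_i$ with $i\in J$. Then $z$ agrees with a multiple $t_iv$ on $A_i$. Differentiate the relation in a constant direction $u$ and evaluate at $z$. This gives $\sum c_i\omega_i(u,z)=0$ for all $u$, that is, $\sum c_it_ia_i=0$. By minimality all $t_i$ are equal. So the $a_i$ span a hyperplane in $\sum_{i\in J}A_i$, and this sum has dimension $|J|$.
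\end{proof}

Let $W$ be a free $\cO$-module of finite rank, viewed also as an affine space. An \emph{arrangement} is a finite set $\Phi$ of surjective linear forms on $W$, taken up to units, such that the rank of each subset is the same over all test fields. Let $W_\Phi\subseteq W$ be the open set on which these forms are invertible. We write $\Arr(W)$ for the poset of arrangements with $W_\Phi\in\cC$.

\begin{lemma}\label{lem:contractible}
If $W\ne0$, the poset $\Arr(W)\setminus\{\emptyset\}$ is contractible.
\end{lemma}

\begin{proof}
We enlarge arrangements by iterated Dilworth truncation, as in \cite{WZ}. Let a finite family of arrangements be given, and choose one vector $v\in W$ that is generic for all of them. Normalize all the forms so that $\varphi(v)=1$. For $\Phi$ in the family, let $\Phi'$ be the set of forms $\varphi-\psi$ on $W/\cO v$, where $\varphi,\psi\in\Phi$ are distinct. By Lemma~\ref{lem:dilworth}, the ranks of its subsets over a test field are determined by the ranks of the subsets of $\Phi$. So $\Phi'$ is an arrangement.

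By induction on the rank of $W$, define $\Phi^+=\Phi\cup(\Phi')^+$, starting from $\emptyset^+=\emptyset$. This is an arrangement, because
\[
\rk(\Psi_1\cup\Psi_2)=1+\rk(\Psi_1'\cup\Psi_2)\qquad\text{for }\emptyset\ne\Psi_1\subseteq\Phi,\ \ \Psi_2\subseteq(\Phi')^+\,.
\]
Its complement is a punctured line over the complement of $(\Phi')^+$, so $\Phi^+\in\Arr(W)$. On the given family, $\Phi\mapsto\Phi^+$ preserves inclusions.

Now take a finite subposet of $\Arr(W)\setminus\{\emptyset\}$. For a generic linear form $h$, the set $\Phi\cup\{h\}$ is an arrangement for every $\Phi$ in this subposet. The inclusions $\Phi\subseteq(\Phi\cup\{h\})^+\supseteq\{h\}$ contract the subposet inside $\Arr(W)\setminus\{\emptyset\}$.
\end{proof}

\begin{proposition}\label{prop:euler}
The composition $E_w\to Q_w(\cO)[2w]\to\Xi_w(\cO)[2w]$ of $Q_w(e)$ with the projection is zero.
\end{proposition}

\begin{proof}
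For $U\in\cC$, consider the pairs $(\Phi,s)$ with $\Phi\in\Arr(W)$ and $s\in W_\Phi(U)$. Order them by reverse inclusion of $\Phi$ with $s$ fixed. Let $\mathsf D_W(U)$ be the nerve of this poset, and let $\mathsf S_W(U)$ be the nerve of the subposet where $\Phi\ne\emptyset$. Put $\mathsf T_W=\mathsf D_W/\mathsf S_W$.

The union of an arrangement on $W_1$ and an arrangement on $W_2$ is an arrangement on $W_1\oplus W_2$. Its complement is the product of the two complements. This defines maps $\mathsf T_{W_1}\wedge\mathsf T_{W_2}\to\mathsf T_{W_1\oplus W_2}$, which make $W\mapsto\mathsf T_W$ a lax symmetric monoidal functor on the groupoid of free modules. Taking reduced chains, we obtain algebras
\[
R'(U)=\bigoplus_r\widetilde\Q[\mathsf T_{\cO^r}(U)]_{h\!\GL_r(\cO)}\,.
\]
The point $(\emptyset,0)$ defines a morphism $R(\cO)\to R'(U)$. If $\Phi\ne\emptyset$ then $s$ is unimodular, so forgetting $\Phi$ defines a morphism $R'(U)\to R^{\mathrm{Th}}(U)$. By \S\ref{sec:classes}, the pullback of the Euler class to $U$ therefore factors, naturally in $U$, as
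\begin{equation}\label{eq:factor}
R(\cO)\lra R'(U)\lra\N(U)^\sharp\,.
\end{equation}

The presheaf $\mathsf D_W$ is the colimit over $\Arr(W)^{\mathrm{op}}$ of the presheaves represented by the objects $W_\Phi\in\cC$, and similarly for $\mathsf S_W$. The colimit of a representable presheaf over $\cC^{\mathrm{op}}$ is a point. Hence
\[
\colim_{\cC^{\mathrm{op}}}\mathsf T_W\simeq|\Arr(W)|\,/\,|\Arr(W)\setminus\{\emptyset\}|\,.
\]
For $W\ne0$ this space is contractible, by Lemma~\ref{lem:contractible} and because $\Arr(W)$ has a least element.

Sifted colimits of algebras are computed on the underlying complexes. So $\colim R'\simeq\Q$, and $\colim Q_w(R')=0$. By \eqref{eq:factor} and \eqref{eq:constant}, the map in the statement factors through this zero object.
\end{proof}

\subsection{Generators of the minimal model}

\begin{proposition}\label{prop:span}
We have $H^iQ(\cO)=0$ for $i\ge2$, and $\LM(\cO)=\cP(\cO)$.
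\end{proposition}

\begin{proof}
In weight one this holds because $\cO$ has trivial Picard group. Suppose that it holds in weights $<w$. Let $A\subseteq\overline N$ be the subalgebra generated by $V_2,\dots,V_{w-1}$, $V_w^{\le0}$ and $\cP_w(\cO)$. It is stable under $d$. The quotient $\overline N(w)/A(w)$ is $H^\bullet\Xi_w(\cO)$ with zero differential.

We claim that $H^i(A(w))=0$ for $i\ge2$. By the induction hypothesis,
\[
A=\textstyle\bigwedge^\bullet\Pb_{\le w}(\cO)\otimes\Sym(V')\,,
\]
where $V'$ lies in degrees $\le0$. The differential of an element of $V'$ is decomposable of degree $\le1$. So it lies in the ideal generated by $V'$, and we may filter $A$ by the powers of this ideal.

On the associated graded complex, $d$ increases the number of exterior factors by at least one. Filter once more, by the degree of the factor $\Sym(V')$. What remains of $d$ increases the number of exterior factors by exactly one. We thus obtain a sum of Chevalley--Eilenberg complexes $\bigwedge^\bullet\Pb_{\le w}(\cO)\otimes M$, where each comodule $M$ lies in a single degree $\le0$ and in nonnegative weights. In weight $w$ we may replace $\Pb_{\le w}(\cO)$ with $\Pb(\cO)$. By Proposition~\ref{prop:cofree}, these complexes have no cohomology in degrees $\ge2$. Both filtrations are finite in each weight and degree, so the claim follows.

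For $i\ge1$ we now have an exact sequence
\[
H^i(\overline N(w))\lra H^i\Xi_w(\cO)\lra H^{i+1}(A(w))=0\,.
\]
The first map is zero by Propositions~\ref{prop:rank} and~\ref{prop:euler}. Hence $\Xi_w(\cO)=0$.
\end{proof}

\section{The motivic realization}\label{sec:real}

\subsection{Semi-local simplices}
Let $F$ be a field containing $k_0$. Let $\cO_m$ be the semi-local ring of the algebraic simplex $\Delta^m_F$ at its vertices. These rings form a simplicial ring $\cO_\bullet$, with $\cO_0=F$. The ring $\cO_1\subset F(t)$ consists of the functions that are regular at $0$ and $1$.

\begin{lemma}\label{lem:loops}
For $w\ge2$, the alternating sums of face maps give an exact sequence
\[
\LM_w(\cO_2)\overset\partial\lra\LM_w(\cO_1)\overset\partial\lra\LM_w(F)\,.
\]
\end{lemma}

\begin{proof}
The realization $|\N(\cO_\bullet)|$ is $\Q$. This is well known (see \cite{Sus03}), and we recall the reason. The simplicial ring $\cO_\bullet$ is contractible, since $t$ connects $0$ and $1$. So every compatible family of invertible matrices on the faces of a simplex extends to a matrix on the simplex. The extension is invertible, because it is invertible at the vertices. Thus $\GL_r(\cO_\bullet)$ is contractible, and $|\B(\cO_\bullet)|\simeq\mathbb N$. Group completion commutes with realization, and the claim follows from (K2).

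Since $Q$ preserves colimits, $|Q_w(\cO_\bullet)|=0$. So the spectral sequence
\[
E^2_{m,j}=H_m\bigl(H^{1-j}Q_w(\cO_\bullet)\bigr)
\]
converges to zero. By Proposition~\ref{prop:span} it lies in the first quadrant. No differential enters or leaves $E^2_{1,0}$, so this group vanishes.
\end{proof}

\subsection{Formal and motivic relations}
We can now compare the two kinds of relations.

\begin{proposition}\label{prop:relations}
Let $F$ be an infinite field and $a\in\A_w(F)$.
\begin{enumerate}
\item If $a\in\R_w(F)$, then $\corM(a)=0$ in $\LM(\overline F)$.
\item If $\corM(a)=0$ in $\LM(F)$, then $a\in\R_w(F)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Both statements are clear for $w=1$, so let $w\ge2$.

(i) We may assume that $a=\Sp_{t\to1}Z-\Sp_{t\to0}Z$, where $\delta Z$ vanishes in $\bigwedge^2\Lf(F(t))$. Then $Z$ has zero symbol. Its tuples are admissible on some punctured line over $\overline F$. In the notation of Lemma~\ref{lem:line}, the element $g(\corM(Z))$ has zero symbol, and so vanishes. Thus $\corM(Z)$ comes from $\LM(\overline F)$, and Lemma~\ref{lem:sp} gives $\corM(a)=0$.

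(ii) We argue by induction on $w$, for all infinite fields at once. If $F$ is algebraic over $\F_p$, then $\Lf(F)=0$ by \eqref{eq:frob}. So we may assume that $F$ contains $k_0$.

Let $C_m$ be the $\Q$-vector space whose basis is the set of admissible $(w+1)$-tuples over $\cO_m$. Then $C_\bullet$ is a simplicial vector space. The simplicial map $\corM\colon C_\bullet\to\LM_w(\cO_\bullet)$ is surjective by Proposition~\ref{prop:span}.

Lift $a$ to an element $\sum n_x[x]$ of $C_0$, again denoted by $a$. Put $a^{(p)}=\sum n_x[x^p]$, where powers are taken entrywise. Each tuple $(1-t)x+tx^p$ is admissible over $\cO_1$, because a difference of its entries is either identically zero or nonzero at both vertices. We get an element
\[
Z_0=\sum n_x\,[(1-t)x+tx^p]\in C_1\qquad\text{with}\qquad\partial Z_0=a^{(p)}-a\,.
\]
We have $\partial\corM(Z_0)=(p^w-1)\corM(a)=0$. By Lemma~\ref{lem:loops}, there is $W\in C_2$ such that $\corM(Z_0)=\partial\corM(W)$. The element $Z=Z_0-\partial W$ then satisfies
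\[
\corM(Z)=0\,,\qquad\partial Z=a^{(p)}-a\,.
\]

View $Z$ as an element of $\A_w(F(t))$. Its cobracket lies in the kernel of $\bigwedge^2\corM$, which is $\ker(\corM)\wedge\A(F(t))$. Only weights $<w$ occur in it. By the induction hypothesis for $F(t)$, the cobracket $\delta Z$ vanishes in $\bigwedge^2\Lf(F(t))$.

On tuples that are admissible over $\cO_1$, specialization at $0$ or $1$ is evaluation. So, by the definition of $\R_w$,
\[
a^{(p)}-a=\Sp_{t\to1}Z-\Sp_{t\to0}Z\in\R_w(F)\,.
\]
By \eqref{eq:frob}, this means that $(p^w-1)a\in\R_w(F)$.
\end{proof}

We say that a field satisfies $(\mathrm{BS}_n)$ if its motivic cohomology $H^i(-,\Q(m))$ vanishes for $i\le0$ and $1\le m<n$.

\begin{theorem}\label{thm:main}
Let $F$ be an infinite field of characteristic $p>0$. There are unique morphisms of Lie coalgebras
\[
\LM(F)\overset{\rho}\lra\Lf(F)\lra\LM(\overline F)
\]
that send each correlator to the correlator of the same tuple. The map $\rho$ is surjective, and the composition is the extension of scalars. Moreover:
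\begin{enumerate}
\item if $F$ is algebraically closed, then $\rho$ is an isomorphism;
\item if $\overline F$ satisfies $(\mathrm{BS}_n)$, then $\rho$ is an isomorphism in weights $\le n$.
\end{enumerate}
In particular, if $F=\overline F$, or if $\overline F$ satisfies Beilinson--Soul\'e vanishing, then the motivic realization $r_{\mathcal M}\colon\Hf(F)\to\HM(F)$ is well defined and is an isomorphism of Hopf algebras.
\end{theorem}

\begin{proof}
The map $\corM\colon\A(F)\to\LM(F)$ is surjective. This follows from Proposition~\ref{prop:span}, unless $F$ is algebraic over $\F_p$, in which case $\LM(F)=0$. Proposition~\ref{prop:relations} now gives both morphisms and their stated properties. It follows that $\rho$ is an isomorphism in every weight in which $\LM(F)\to\LM(\overline F)$ is injective. This proves (i).

For (ii), recall that the rational motivic cohomology of $F$ injects into that of $\overline F$, by transfers. So $F$ also satisfies $(\mathrm{BS}_n)$. Suppose that the kernel of $\LM(F)\to\LM(\overline F)$ is nonzero, and take a nonzero element in it of the lowest weight $m$. Its cobracket is zero. If $m\le n$, then by Remark~\ref{rem:BS} it is a class in $H^1(F,\Q(m))$ that dies over $\overline F$, which is impossible.

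The last statement follows by applying $U^c$ to $\rho^{-1}$.
\end{proof}

\subsection{The conjecture on algebraic \texorpdfstring{$K$}{K}-theory}

\begin{theorem}\label{thm:K}
Let $F$ be an infinite field of characteristic $p>0$ such that $\overline F$ satisfies $(\mathrm{BS}_n)$. Then there are isomorphisms
\[
\gr^n_\gamma K_{2n-i}(F)_\Q\cong H^i(\Hf(F),\Q)_n\,,\qquad1\le i\le n\,,
\]
which are functorial for embeddings of such fields.
\end{theorem}

\begin{proof}
Let $\Sym(V)$ be the minimal model of $\N(F)$. By Proposition~\ref{prop:span} and Remark~\ref{rem:BS}, the space $V_m$ lies in degree $1$ for $m<n$, and $V_n$ lies in degrees $\le1$. So the weight $n$ part of the model is the direct sum of $V_n^{\le0}$ and the weight $n$ part of the Chevalley--Eilenberg complex of $\LM(F)$. In positive degrees this description is respected by morphisms of minimal models. Using Theorem~\ref{thm:main}, we obtain for $i\ge1$
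\[
\gr^n_\gamma K_{2n-i}(F)_\Q\cong H^i(F,\Q(n))\cong H^i(\LM(F))_n\cong H^i(\Lf(F))_n\cong H^i(\Hf(F),\Q)_n\,.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:equiv}
For a prime $p$, the following are equivalent:
\begin{enumerate}
\item every field of characteristic $p$ satisfies Beilinson--Soul\'e vanishing;
\item functorial isomorphisms \eqref{eq:K} exist for all infinite fields of characteristic $p$ and all $1\le i\le n$;
\item functorial isomorphisms \eqref{eq:K} exist for these fields, for $i=1$ and all $n$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:K}, we only need to deduce (i) from (iii). Finite fields satisfy the vanishing, so let $F$ be infinite. Take $x\in H^{-j}(F,\Q(m))$ with $j\ge0$ and $m\ge1$, and put $F'=F(t_0,\dots,t_j)$ and $n=m+j+1$. By \cite[\S2.3]{CMRR}, the map $H^1(\Lf(F))_n\to H^1(\Lf(F'))_n$ is an isomorphism. By (iii), the class $x\cdot\{t_0,\dots,t_j\}\in H^1(F',\Q(n))$ therefore comes from $F$. Its iterated residue, which is $\pm x$, is then zero.
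\end{proof}

\begin{remark}\label{rem:zero}
One expects Theorem~\ref{thm:main} to hold in characteristic zero as well. The main obstacle for our method is Proposition~\ref{prop:cofree}. Its proof uses the Frobenius map both to separate weights and to reach general position. The distribution relations also separate weights, but only after roots of the arguments are adjoined. Doing this on the simplices of \S\ref{sec:real} turns their edges into curves of higher genus, whereas the relations $\R(F)$ come only from rational curves.
\end{remark}

\end{document}
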